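\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bfseries Upper Bounds for Moments of $L$-functions\\ from a Positive Proportion of Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an $L$-function of degree $d$ and for $dk>2$, upper bounds of the conjectured order for the $2k$-th moment have so far required the Riemann hypothesis. We show that a positive proportion of the zeros is enough, provided that it is present in every short interval. If more than $1-2/(dm)$ of the expected zeros lie on, or suitably near, the critical line, then the $2k$-th moment has the conjectured order of magnitude for all real $0<k<m$. The other zeros may lie anywhere in the critical strip. For the Riemann zeta function, more than one third of the zeros gives all $k<3$, and more than two thirds gives all $k<6$. The proof uses neither twisted moments nor the explicit formula.
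\end{abstract}

\section{INTRODUCTION}

Let $\mathcal S$ be the class of $L$-functions
\[
L(s)=L(s,f)=\sum_{n=1}^\infty\frac{f(n)}{n^s}=\prod_pL_p(s),\qquad
L_p(s)=\prod_{i=1}^d\Bigl(1-\frac{\alpha_i(p)}{p^s}\Bigr)^{-1},
\]
in the sense of \cite[\S5.1]{IK}, for which $\abs{\alpha_i(p)}\le1$. We always assume that, for some $N_f>0$,
\begin{equation}\label{eq:mertens}
\sum_{p\le X}\frac{\abs{f(p)}^2}{p}=N_f\log\log X+O(1).
\end{equation}
The conjectures of \cite{KS,CFKRS} predict, in particular, the size of all moments of $L(s)$ on the critical line.

\begin{conj}\label{conj}
For every real $k>0$, we have
\[
\int_T^{2T}\abs{L(\tfrac12+it)}^{2k}dt\asymp T(\log T)^{N_fk^2}.
\]
\end{conj}

The lower bound is now a theorem. Building on Heath-Brown \cite{HB} and Heap--Soundararajan \cite{HS}, Gun, Kumar and Thakur \cite{GKT} proved it for every $L\in\mathcal S$ satisfying \eqref{eq:mertens} and every $k>0$.

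Much less is known about the upper bound. Heap, Radziwi\l\l\ and Soundararajan \cite{HRS} proved it for $\zeta(s)$ when $k\le2$, and Hagen \cite{Hagen} treated products of Dirichlet and modular $L$-functions when $dk\le 2$. For $dk>2$ even the bound $T^{1+\varepsilon}$ is open. The best exponents of $T$ are $\frac54-\frac1{60}+\varepsilon$ for the sixth moment of $\zeta(s)$ \cite{dFP}, and $\frac43+\varepsilon$ for the second moment of a $\operatorname{GL}_3$ $L$-function \cite{DLY}. Under the Riemann hypothesis, Harper \cite{Harper}, sharpening Soundararajan \cite{Sound}, obtained the upper bound for $\zeta(s)$ for all $k$ (see \cite{MTB,DKM} for other $L$-functions).

These conditional proofs start from an inequality for $\log\abs{L(\frac12+it)}$ in which each zero is discarded by positivity, because it lies on the critical line. They make no use of the weaker kind of information that zero-detecting methods supply, namely that some proportion of the zeros lie on the line. In this article we show that such information suffices, if it is available locally.

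For an interval $I=[t,t+h]$ with $t\ge2$ and $0<h\le1$, let $N(I)$ be the number of non-trivial zeros of $L(s)$ with ordinate in $I$, counted with multiplicity. Its expected value is
\[
E(I)=\frac{d}{2\pi}\,h\log t.
\]
Let $N^\circ(I)$ count those zeros which lie in the closed disc having the segment $\frac12+iI$ as a diameter. Thus $N^\circ(I)$ is at least the number of zeros on the critical line with ordinate in $I$. For $0\le\lambda\le1$ we consider the following statement.

\medskip
\noindent\textbf{Hypothesis $Z(\lambda)$.} \emph{For every $\varepsilon>0$, the inequality
\begin{equation}\label{eq:Z}
N^\circ(I)\ge\min\{N(I),\lambda E(I)\}-\varepsilon E(I)
\end{equation}
holds whenever $E(I)$ is sufficiently large.}
\medskip

The minimum is needed because, even under the Riemann hypothesis, a very short interval may contain far fewer zeros than expected. Once an interval has $\lambda E(I)$ zeros on the critical line, \eqref{eq:Z} says nothing about its other zeros. Our main result is the following.

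\begin{thm}\label{thm:main}
Let $L\in\mathcal S$ have degree $d$ and satisfy \eqref{eq:mertens}, and let $m\ge1$ be an integer. Suppose that $Z(\lambda)$ holds for some
\[
\lambda>1-\frac{2}{dm}.
\]
Then, for all real $0<k<m$ and sufficiently large $T$, we have
\[
\int_T^{2T}\abs{L(\tfrac12+it)}^{2k}dt\asymp T(\log T)^{N_fk^2}.
\]
\end{thm}

In Section~\ref{sec:fixed} we prove a variant. If \eqref{eq:Z} is assumed only for intervals whose length is bounded below, with $\lambda\ge1-2/(dm)$, then the $2m$-th moment is $O_\varepsilon(T^{1+\varepsilon})$.

\begin{rmk}
The Riemann hypothesis for $L(s)$ gives $N^\circ(I)=N(I)$, and hence $Z(1)$. So Theorem~\ref{thm:main} contains Harper's theorem, with a different proof. At the other end, $Z(0)$ is trivial, and the threshold $1-2/(dm)$ vanishes exactly when $dm=2$, which is where the unconditional results stop. We stress that the theorem is conditional. We cannot prove $Z(\lambda)$ for any $\lambda>0$, and we obtain no new unconditional moment bound.
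\end{rmk}

\begin{rmk}
The threshold has a simple interpretation. For large $U$, the function $1+UY^{1/2-s}$ has $\frac1{2\pi}\log Y$ zeros per unit height to the right of the critical line. Together with their mirror images, these would be a proportion $2\log Y/(d\log T)$ of the zeros of $L(s)$. This equals $2/(dm)$ when $Y=T^{1/m}$, the greatest length for which the mean value theorem gives the $2m$-th moment of a Dirichlet polynomial.

Links between local counts of zeros and large values go back to Backlund's criterion for the Lindel\"of hypothesis \cite[Theorem 13.5]{Tit}. For zeros near $\sigma=1$ and very large partial sums, see \cite{GS,DWWZ}.
\end{rmk}

We record three cases of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:zeta}
Suppose that $\zeta(s)$ satisfies $Z(\lambda)$. Then
\[
\int_T^{2T}\abs{\zeta(\tfrac12+it)}^{2k}dt\asymp T(\log T)^{k^2}
\]
for $0<k<3$ if $\lambda>\frac13$, for $0<k<4$ if $\lambda>\frac12$, and for $0<k<6$ if $\lambda>\frac23$.
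\end{cor}

On average over $[0,T]$, all these proportions have been exceeded. Levinson \cite{Lev} passed $\frac13$, and it is now known that more than $\frac23$ of the zeros lie on the critical line \cite{AF}. What is missing in Corollary~\ref{cor:zeta} is therefore uniformity over short intervals, and not a larger proportion.

\begin{cor}\label{cor:dedekind}
Let $K$ be a number field of degree $d$ with normal closure $\widetilde K$. Put $G=\operatorname{Gal}(\widetilde K/\mathbb Q)$, $H=\operatorname{Gal}(\widetilde K/K)$ and $M_K=\#H\backslash G/H$. If $\zeta_K(s)$ satisfies $Z(\lambda)$ for some $\lambda>1-2/(dm)$, then its $2k$-th moment is $\asymp T(\log T)^{M_Kk^2}$ for $0<k<m$.
\end{cor}

\begin{cor}\label{cor:pi}
Let $\pi$ be a unitary cuspidal automorphic representation of $\operatorname{GL}_d(\mathbb A_{\mathbb Q})$ satisfying the Ramanujan conjecture. If $L(s,\pi)$ satisfies $Z(\lambda)$ for some $\lambda>1-2/(dm)$, then its $2k$-th moment is $\asymp T(\log T)^{k^2}$ for $0<k<m$. In particular, when $d=3$, any $\lambda>\frac13$ gives all $0<k<1$.
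\end{cor}

The corollaries are proved in Section~\ref{sec:cor}. Implied constants may depend on $f$, $k$, $m$, $\lambda$ and on the fixed parameters $x$, $\delta$ introduced below. They never depend on $T$, $t$ or $j$, unless this is shown by a subscript.

\section{SETUP AND PLAN OF PROOF}\label{sec:setup}

By \cite{GKT}, only the upper bound needs proof. Let $T$ be large and put $\LL=\log T$. We use the following standard facts \cite[Chapter 5]{IK}. The poles and trivial zeros of $L(s)$ have bounded ordinates. For a suitable integer $\kappa\ge0$, the function $(1-1/s)^\kappa L(s)$ is holomorphic and of polynomial growth in $\sigma\ge\frac12$. Finally, by the functional equation and Stirling's formula,
\begin{equation}\label{eq:FE}
\log\abs{L(\tfrac12-a+i\tau)}=\log\abs{L(\tfrac12+a+i\tau)}+da\LL+O(1)
\end{equation}
for bounded $a\ge0$ and $\tau\asymp T$. When a real number $t$ is understood, we write
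\[
s_z=\tfrac12+it+\frac z\LL,\qquad \br z=(1+\abs z)^{3/4}\qquad(z\in\mathbb C).
\]

We first pass to points at which $\abs L$ is close to a maximum. Put $W(t)=\max_{-1\le y\le1}\abs{L(s_{iy})}$, and let $\PP$ be the set of $t\in[T/2,3T]$ such that
\begin{equation}\label{eq:peak}
\abs{L(s_{iy})}\le W(t)\exp\bigl(1+\abs y^{3/4}\bigr)\qquad\text{for all real }y.
\end{equation}
We call these points \emph{peaks}. We claim that, for every $k>0$,
\begin{equation}\label{eq:topeaks}
\int_T^{2T}\abs{L(\tfrac12+it)}^{2k}dt\ll T+\int_\PP W(t)^{2k}dt.
\end{equation}
Indeed, let $t_0\in[T,2T]$ with $\abs{L(\frac12+it_0)}\ge1$, and let $\tau=t_1$ maximize
\[
\abs{L(\tfrac12+i\tau)}\exp\bigl(-(\LL\abs{\tau-t_0})^{3/4}\bigr)
\]
over all real $\tau$. By polynomial growth, $t_1$ exists and $\abs{t_1-t_0}\le\LL$. As $y^{3/4}$ is subadditive, every $t$ with $\abs{t-t_1}\le1/\LL$ is a peak and satisfies
\[
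\abs{L(\tfrac12+it_0)}\le W(t)\exp\bigl(1-(\LL\abs{t-t_0})^{3/4}\bigr).
\]
Hence $\abs{L(\frac12+it_0)}^{2k}\ll\LL\int_\PP W(t)^{2k}\exp(-2k(\LL\abs{t-t_0})^{3/4})\,dt$. Integrating over $t_0$ gives \eqref{eq:topeaks}.

Next we split the primes into blocks, in the manner of \cite{Harper,RS}. For $j\ge1$, put
\[
r_j=2^j,\qquad X_j=T^{\sqrt j/r_j}.
\]
Then $X_{j+1}<X_j\le X_{j+1}^2$, so that $\sum_{X_{j+1}<p\le X_j}1/p\ll1$. Let
\[
P_j(s)=\sum_{p\le X_j}\log L_p(s),\qquad
Q_j(s)=\sum_{X_{j+1}<p\le X_j}\frac{f(p)}{p^s},\qquad
\widetilde Q_j(s)=\frac{Q_j'(s)}{\log X_j}.
\]
All three vanish once $X_j<2$. Estimating the higher prime powers trivially, we have for $\sigma\ge\frac12$
\begin{equation}\label{eq:block}
P_j-P_{j+1}=Q_j+O(1),\qquad P_j'-P_{j+1}'=\bigl(\widetilde Q_j+O(1)\bigr)\log X_j.
\end{equation}
Put
\[
F_j(s)=L(s)e^{-P_j(s)},
\]
which is $L(s)$ with the Euler factors at $p\le X_j$ removed. Fix $0<x\le2$. Let $D_j(s)$ and $M_j(s)$ consist of the terms with $n\le T^x$ in the Dirichlet series of $F_j(s)$ and $1/F_j(s)$, respectively. Their coefficients are bounded by the divisor function $\tau_d(n)$, and vanish if $n$ has a prime factor $p\le X_j$.

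For a Dirichlet polynomial $A$ and $\alpha>0$, define
\[
[A]_\alpha(t)=\sup_{y\in\mathbb R}\frac{\abs{A(s_{iy})}}{(1+\abs y)^\alpha}.
\]
Let $\G_j$ be the set of $t\in[T/2,3T]$ such that
\[
[Q_l]_{1/20}(t)\le r_l^{3/5}\quad\text{and}\quad[\widetilde Q_l]_{1/20}(t)\le r_l^{3/5}\qquad\text{for all }l\ge j.
\]
These sets increase with $j$, and eventually equal $[T/2,3T]$. Finally, put
\[
V_j(t)=\log W(t)-\Re P_j(s_0),\qquad R_j(t)=\max\{[D_j]_1(t),[M_j]_1(t)\}.
\]
Thus $V_j(t)$ measures how far $\abs L$ exceeds its partial Euler product near $\frac12+it$. The theorem rests on two lemmas.

\begin{lem}\label{lem:mean}
Let $x<1/m$. There are constants $c,C>0$ such that, for all sufficiently large $j$ and $T$,
\begin{align}
\int_{\G_j}e^{2k\Re P_j(s_0)}dt&\ll T\LL^{N_fk^2},\label{eq:m1}\\
\int_{\G_j\setminus\G_{j-1}}e^{2k\Re P_j(s_0)}dt&\ll e^{-cr_j\sqrt j}\,T\LL^{N_fk^2},\label{eq:m2}\\
\int_{\G_j}e^{2k\Re P_j(s_0)}R_j(t)^{2m}dt&\ll r_j^C\,T\LL^{N_fk^2}.\label{eq:m3}
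\end{align}
\end{lem}

\begin{lem}\label{lem:key}
Assume $Z(\lambda)$, and let $x>\frac d2(1-\lambda)$ and $0<\delta<1$. The following holds for all sufficiently large $j$ and $T$. If $t\in\PP\cap\G_j$ and $r_j\le V_j(t)\le3r_j$, then
\[
R_j(t)\ge e^{(1-\delta)V_j(t)}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\lambda>1-2/(dm)$, we may fix $x$ with $\frac d2(1-\lambda)<x<\frac1m$. Take $\delta=(m-k)/(2m)$, and let $j_0$ be a large constant.

Given $t\in\PP$, let $l\ge j_0$ be the least index with $t\in\G_l$. If $V_l(t)\le r_l$, then
\[
W(t)^{2k}\le e^{2kr_l}e^{2k\Re P_l(s_0)}.
\]
Otherwise, let $j\ge l$ be the largest index with $V_j(t)>r_j$. It exists because $V_j(t)$ is eventually constant in $j$. We have $t\in\G_j$, and \eqref{eq:block} gives
\begin{equation}\label{eq:stop}
r_j<V_j(t)\le V_{j+1}(t)+r_j^{3/5}+O(1)\le3r_j.
\end{equation}
Since $2m(1-\delta)-2k=m-k$, Lemma~\ref{lem:key} then yields
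\[
W(t)^{2k}=e^{2kV_j(t)}e^{2k\Re P_j(s_0)}\le e^{-(m-k)r_j}e^{2k\Re P_j(s_0)}R_j(t)^{2m}.
\]
Summing over the possible values of $l$ and $j$, and using Lemma~\ref{lem:mean}, we obtain
\[
\int_\PP W(t)^{2k}dt\ll T\LL^{N_fk^2}\Bigl(e^{2kr_{j_0}}+\sum_{l>j_0}e^{2kr_l-cr_l\sqrt l}+\sum_{j\ge j_0}r_j^Ce^{-(m-k)r_j}\Bigr).
\]
Both series converge, and the theorem follows from \eqref{eq:topeaks}.
\end{proof}

Lemma~\ref{lem:mean} involves only short Dirichlet polynomials, and is proved in Section~\ref{sec:mean}. The hypothesis on zeros enters only in Lemma~\ref{lem:key}, which is proved in Section~\ref{sec:key}.

The idea there is as follows. If $F_j$ is much larger at a peak than its truncation $D_j$, then convexity forces $\abs{F_j}$ to decay like $T^{-x(\sigma-1/2)}$ to the right of the peak. By the functional equation and Jensen's formula, small discs around the peak then contain on average at most a proportion $1-2x/d<\lambda$ of their expected zeros. On the other hand, $\log\abs{F_j}$ is negligible further to the right, and unique continuation shows that many zeros must lie in between. These two conclusions contradict \eqref{eq:Z}.

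\section{PROOF OF LEMMA \ref{lem:mean}}\label{sec:mean}

For $B(s)=\sum b(n)n^{-s}$, write $\|B\|^2=\sum\abs{b(n)}^2/n$. We need two auxiliary lemmas.

\begin{lem}\label{lem:max}
Let $A$ and $B$ be Dirichlet polynomials of lengths $Y_A\le T^2$ and $Y_B$, involving disjoint sets of primes. Suppose that the coefficients of $A$ are bounded in modulus by those of a Dirichlet polynomial $A_0$. If $q$ is an integer with $q\alpha\ge1$, then
\[
\int_0^{3T}\abs{B(s_0)}^2[A]_\alpha(t)^{2q}dt\ll q4^q\,(T+Y_A^qY_B)\,\|B\|^2\|A_0^q\|^2,
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Put $a(y)=A(s_{iy})$. The supremum of $\abs{a(y)}^{2q}(1+\abs y)^{-2}$ is at most its total variation. Hence
\[
[A]_\alpha(t)^{2q}\ll q\int_{-\infty}^\infty\frac{\abs{a(y)}^{2q}+\abs{a'(y)}^{2q}}{(1+\abs y)^2}\,dy.
\]
For fixed $y$, both $a(y)$ and $a'(y)$ are Dirichlet polynomials in $s_0$, whose coefficients are bounded by those of $2A_0$. We apply the mean value theorem \cite[Theorem 9.1]{IK} to $Ba^q$ and $B(a')^q$. The norms factor because the two sets of primes are disjoint.
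\end{proof}

\begin{lem}\label{lem:euler}
Let $\eta>0$. For all $j$ that are large in terms of $f$, $k$ and $\eta$, there is a Dirichlet polynomial $B_j$ of length at most $T^\eta$, involving only primes $p\le X_j$, such that
\[
\|B_j\|^2\ll\LL^{N_fk^2}\qquad\text{and}\qquad e^{k\Re P_j(s_0)}\ll\abs{B_j(s_0)}\quad(t\in\G_j).
\]
\end{lem}

\begin{proof}
Let $f_k(n)$ be the Dirichlet coefficients of $L(s)^k$. Then $f_k(p)=kf(p)$ and $\abs{f_k(n)}\le\tau_{\lceil dk\rceil}(n)$. For $l\ge j$ and $\abs\xi<\sqrt2$, put
\[
\Psi_l(\xi)=\prod_{X_{l+1}<p\le X_l}\prod_{i=1}^d\Bigl(1-\frac{\xi\alpha_i(p)}{p^{s_0}}\Bigr)^{-k}=\sum_n\frac{\xi^{\Omega(n)}f_k(n)}{n^{s_0}},
\]
where $n$ runs over the integers composed of primes in $(X_{l+1},X_l]$. Let $b_l(s_0)$ be the part of $\Psi_l(1)$ with $\Omega(n)\le r_l^{2/3}$.

If $t\in\G_j$ and $\abs\xi\le\frac54$, then $\log\Psi_l(\xi)=k\xi Q_l(s_0)+O(1)\ll r_l^{3/5}$. Cauchy's inequalities on $\abs\xi=\frac54$ therefore give, for large $j$,
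\[
\abs{\frac{b_l(s_0)}{\Psi_l(1)}-1}\le\Bigl(\frac45\Bigr)^{r_l^{2/3}}\exp\bigl(O(r_l^{3/5})\bigr)\le\frac1{r_l}.
\]
Put $B_j=\prod_{l\ge j}b_l$. Since $\prod_{l\ge j}\Psi_l(1)=e^{kP_j(s_0)}$, the pointwise bound follows. The length of $B_j$ is at most $T^\theta$ with $\theta=\sum_{l\ge j}\sqrt l\,2^{-l/3}$, and $\theta\le\eta$ for large $j$. Finally, by \eqref{eq:mertens},
\[
\|B_j\|^2\le\prod_{p\le T}\Bigl(1+\frac{k^2\abs{f(p)}^2}p+O(p^{-2})\Bigr)\ll\LL^{N_fk^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
Apply Lemma~\ref{lem:euler} with $\eta=\min\{\frac12,1-mx\}$. In each integral we may replace $e^{2k\Re P_j(s_0)}$ by $\abs{B_j(s_0)}^2$. Then \eqref{eq:m1} follows from the mean value theorem.

For \eqref{eq:m2}, put $l=j-1$ and $q=\lfloor r_l/(2\sqrt l)\rfloor$, so that $q\ge20$ and $X_l^q\le T^{1/2}$. On $\G_j\setminus\G_{j-1}$ we have
\[
1\le r_l^{-6q/5}\bigl([Q_l]_{1/20}(t)^{2q}+[\widetilde Q_l]_{1/20}(t)^{2q}\bigr).
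\]
Both polynomials involve only primes $p>X_j$. They are majorized by $A_0=\sum_{X_j<p\le X_l}d\,p^{-s}$, and
\[
\|A_0^q\|^2\le q!\Bigl(\sum_{X_j<p\le X_l}\frac{d^2}p\Bigr)^q\le(C_1q)^q
\]
for a constant $C_1$. By Lemma~\ref{lem:max}, the integral in \eqref{eq:m2} is
\[
\ll T\LL^{N_fk^2}\bigl(8C_1qr_l^{-6/5}\bigr)^q\le T\LL^{N_fk^2}r_l^{-q/6}
\]
for large $j$. Since $q\log r_l\gg r_j\sqrt j$, this proves \eqref{eq:m2}.

For \eqref{eq:m3}, apply Lemma~\ref{lem:max} to $D_j$ and $M_j$ with $q=m$. Here we take $A_0=\sum\tau_d(n)n^{-s}$, summed over the $n\le T^x$ free of primes $p\le X_j$. Then
\begin{equation}\label{eq:rough}
\|A_0^m\|^2\le\prod_{X_j<p\le T^2}\bigl(1+O(1/p)\bigr)\ll r_j^C,
\end{equation}
because $\log T/\log X_j\le r_j$. As $T^{mx+\eta}\le T$, this gives \eqref{eq:m3}.
\end{proof}

\section{PROOF OF LEMMA \ref{lem:key}}\label{sec:key}

We first show that on $\G_j$ the partial Euler product varies slowly.

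\begin{lem}\label{lem:slow}
If $t\in\G_j$ and $\Re z\ge0$, then $P_j(s_z)-P_j(s_0)\ll\br z$.
\end{lem}

\begin{proof}
Let $l\ge j$. We apply the maximum principle to $Q_l(s_z)(1+z)^{-1/20}$, which is bounded in $\Re z\ge0$, and likewise to $\widetilde Q_l$. This gives
\[
\abs{Q_l(s_z)}+|\widetilde Q_l(s_z)|\ll r_l^{3/5}(1+\abs z)^{1/20}.
\]
By \eqref{eq:block}, the values of $P_l-P_{l+1}$ at $s_z$ and $s_0$ therefore differ by
\[
\ll r_l^{3/5}(1+\abs z)^{1/20}\min\Bigl\{1,\frac{\abs z\sqrt l}{r_l}\Bigr\}\le\br z\,l^{7/20}r_l^{-1/10},
\]
where we used $\min\{1,\theta\}\le\theta^{7/10}$. Summing over $l\ge j$ completes the proof.
\end{proof}

As in the convexity argument of \cite{HB,GKT}, we shall exploit the fact that a Dirichlet series minus its truncation is small far to the right. We need a pointwise form of this principle. For $\Re z\ge0$ we have
\begin{equation}\label{eq:power}
\tfrac14\br z\le\Re(1+z)^{3/4}\le\br z,
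\end{equation}
since $2^{-3/8}\cos(3\pi/8)>\frac14$.

\begin{lem}\label{lem:PL}
Let $a\ge0$ and $C>0$. Let $G(z)$ be holomorphic in $\Re z\ge0$, and suppose that $G(z)e^{az}$ has polynomial growth there. If $\abs{G(iy)}\le e^{U+C\br y}$ for all real $y$, then
\[
\abs{G(z)}\le\exp\bigl(U-a\Re z+4C\br z\bigr)\qquad(\Re z\ge0).
\]
\end{lem}

\begin{proof}
By \eqref{eq:power}, the function $G(z)\exp(az-4C(1+z)^{3/4})$ is bounded in the half-plane, and has modulus at most $e^U$ on its boundary. The maximum principle gives the result.
\end{proof}

We also use the following compactness theorem (see \cite[Theorem 4.1.9]{Hor}). Rescaling $\log\abs L$ and passing to a subharmonic limit is a standard device in the theory of entire functions.

\begin{lem}\label{lem:compact}
Let $u_n$ be subharmonic functions on a domain in $\mathbb C$ which are locally uniformly bounded above, and which do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\mathrm{loc}}$ to a subharmonic function $u$. Along this subsequence, the Riesz measures $\Delta u_n/2\pi$ converge weakly to $\Delta u/2\pi$, and $\limsup u_n(w_n)\le u(w)$ whenever $w_n\to w$ in the domain.
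\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Suppose that the lemma is false. Then there is a sequence of triples $(T,j,t)$, indexed by $n$, with $T\to\infty$, $j\to\infty$ and $t\in\PP\cap\G_j$, such that $V=V_j(t)$ satisfies
\begin{equation}\label{eq:contra}
r_j\le V\le3r_j,\qquad R_j(t)<e^{(1-\delta)V}.
\end{equation}
In particular $V\to\infty$. Limits are taken along this sequence, and we drop the index $j$ from $F_j$, $D_j$ and $M_j$.

We note that $V\le C_0\LL$ for a constant $C_0$. This is clear if $r_j\le\LL$. If $r_j>\LL$, then $X_j\le e^{\sqrt j}$, so that trivially $P_j(s_0)=o(r_j)=o(V)$, while $\log W(t)\le O(\LL)$.

\medskip
\emph{Step 1: convexity.} By \eqref{eq:peak} and Lemma~\ref{lem:slow}, we have $\abs{F(s_{iy})}\le\exp(V+O(\br y))$. By \eqref{eq:contra}, both $\abs{D(s_{iy})}$ and $\abs{M(s_{iy})}$ are at most $(1+\abs y)e^{(1-\delta)V}$. The Dirichlet series of $F-D$ and of $FM-1$ contain only integers exceeding $T^x$, so these functions are $O_T(e^{-x\Re z})$ at $s_z$ when $\Re s_z\ge2$.

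The factor $(1-1/s)^\kappa$ has modulus $1$ on the critical line, and modulus at least $2^{-\kappa}$ when $\abs{s-1}\ge1$. We multiply by it to remove the pole, and apply Lemma~\ref{lem:PL} with $a=0$ or $a=x$. We obtain a constant $C\ge1$ such that, whenever $\Re z\ge0$ and $\abs{s_z-1}\ge1$,
\begin{align}
\abs{F(s_z)}&\le\exp\bigl(V+C\br z\bigr),\label{eq:a}\\
\abs{D(s_z)},\ \abs{M(s_z)}&\le\exp\bigl((1-\delta)V+C\br z\bigr),\label{eq:b}\\
\abs{F(s_z)-D(s_z)}&\le\exp\bigl(V-x\Re z+C\br z\bigr),\label{eq:c}\\
\abs{F(s_z)M(s_z)-1}&\le\exp\bigl(2V-x\Re z+C\br z\bigr).\label{eq:d}
\end{align}

\medskip
\emph{Step 2: behaviour on the right.} Put $B=1+16C/x$. We claim that
\begin{equation}\label{eq:right}
\log\abs{F(s_z)}=o(V)\qquad\text{uniformly for }\Re z\ge2BV,\ \abs z\le3BV.
\end{equation}
Let
\[
\phi(z)=z-BV-B(1+z)^{3/4},\qquad\mathcal R=\{z:\Re z>0,\ \Re\phi(z)>0\}.
\]
Let $z$ lie in the closure of $\mathcal R$. By \eqref{eq:power} we have $\Re z\ge BV+\frac14B\br z$. If $\abs{z'-z}\le\frac12\Re z$, then $\br{z'}\le2\br z$, and so
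\[
x\Re z'\ge8V+C\br{z'}.
\]
This forces $\abs{s_{z'}-1}\ge1$, since otherwise $\Re z'\le2\LL$ and $\abs{z'}\ge T$. Hence \eqref{eq:d} gives $\abs{FM-1}\le\frac12$ at $s_{z'}$.

By \eqref{eq:a} and \eqref{eq:b}, it follows that $\log\abs{F(s_{z'})}$ is harmonic and $O(\Re z)$ on the disc $\abs{z'-z}\le\frac12\Re z$. The gradient estimate for harmonic functions now shows that
\[
g(z):=\frac1\LL\,\frac{F'}{F}(s_z)\ll1
\]
on the closure of $\mathcal R$.

Put $a=\log X_j/\LL=\sqrt j/r_j$. The Dirichlet series of $F'/F$ contains only integers exceeding $X_j$. So $g(z)\ll_{T,j}e^{-a\Re z}$ when $\Re s_z\ge2$, and therefore $g(z)e^{a\phi(z)}$ is a bounded holomorphic function on $\mathcal R$. On the boundary of $\mathcal R$ we have $\Re\phi=0$, so this function is $O(1)$ there. By the maximum principle for bounded functions,
\[
g(z)\ll e^{-a\Re\phi(z)}\qquad(z\in\mathcal R).
\]
For $z$ as in \eqref{eq:right} and $\xi\ge0$, we have
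\[
\Re\phi(z+\xi)\ge BV+\xi-B\br z-B\xi^{3/4}>\xi/2
\]
once $V$ is large. Since $F(s)\to1$ as $\sigma\to\infty$, we conclude that
\[
\bigl|\log\abs{F(s_z)}\bigr|\le\int_0^\infty\abs{g(z+\xi)}\,d\xi\ll\frac1a\le\frac V{\sqrt j}.
\]
This proves \eqref{eq:right}.

\medskip
\emph{Step 3: passage to the limit.} On the disc $\abs w<3B$, define
\[
u_n(w)=\frac1V\bigl(\log\abs{L(s_{Vw})}-\Re P_j(s_0)\bigr).
\]
Since $V\le C_0\LL$, the points $s_{Vw}$ lie within a bounded distance of $\frac12+it$. Hence $u_n$ is subharmonic. Its Riesz measure $\nu_n$ gives mass $1/V$ to each $w$ for which $s_{Vw}$ is a zero of $L$, counted with multiplicity.

By Lemma~\ref{lem:slow}, we have $u_n(w)=V^{-1}\log\abs{F(s_{Vw})}+o(1)$ for $\Re w\ge0$. Thus \eqref{eq:b}, \eqref{eq:c}, \eqref{eq:FE} and \eqref{eq:right} give, uniformly on the disc,
\begin{align}
u_n(w)&\le\max\{1-\delta,\,1-x\Re w\}+o(1)&&(\Re w\ge0),\label{eq:u1}\\
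u_n(-\overline w)&=u_n(w)+d\,\Re w+o(1)&&(\Re w\ge0),\label{eq:u2}\\
u_n(w)&=o(1)&&(\Re w\ge2B).\label{eq:u3}
\end{align}
Also, by the definitions of $W(t)$ and $V$, we have $u_n(w_n)=1$ for some $w_n$ with $\abs{w_n}\le1/V$.

By Lemma~\ref{lem:compact}, after passing to a subsequence, $u_n$ converges to a subharmonic function $u$ with Riesz measure $\nu=\lim\nu_n$. The relations \eqref{eq:u1}--\eqref{eq:u3} hold for $u$ almost everywhere, without the error terms. Moreover,
\begin{equation}\label{eq:u0}
u(0)\ge1.
\end{equation}

\medskip
\emph{Step 4: counting zeros.} Put $\rho_0=\min\{1/(2C_0),\,1/(30d),\,\delta/x\}$ and fix $0<\rho<\rho_0$. We claim that the convex open set
\[
S_\rho=\{w:\ \Re w>\rho,\ \abs{\Im w}<\rho,\ \abs w<3B\}
\]
has $\nu(S_\rho)>0$. If not, then $u$ is harmonic on $S_\rho$. By \eqref{eq:u3} it vanishes on an open subset of $S_\rho$, and hence on all of $S_\rho$. Now $S_\rho$ meets the disc $\abs w<2\rho$ in a set of area at least $\rho^2$. On the rest of this disc $u\le1+2d\rho$ almost everywhere, by \eqref{eq:u1} and \eqref{eq:u2}. The sub-mean value inequality gives
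\[
u(0)\le\Bigl(1-\frac1{4\pi}\Bigr)(1+2d\rho)<1,
\]
which contradicts \eqref{eq:u0}. This proves the claim.

Consider the interval $I=[t-\rho V/\LL,\ t+\rho V/\LL]$. Its length is at most $1$, and
\[
E(I)=(1+o(1))\frac{d\rho V}\pi\to\infty.
\]
We have $N^\circ(I)=V\nu_n(\{\abs w\le\rho\})$. Since $S_\rho$ is open, we also have
\[
N(I)-N^\circ(I)\ge V\nu_n(S_\rho)\ge\bigl(\nu(S_\rho)+o(1)\bigr)V.
\]
So $N^\circ(I)$ falls short of $N(I)$ by a fixed positive multiple of $E(I)$. Hypothesis $Z(\lambda)$ therefore forces $N^\circ(I)\ge(\lambda+o(1))E(I)$. Passing to the limit on the compact disc $\abs w\le\rho$, we get
\begin{equation}\label{eq:mass}
\nu(\{\abs w\le\rho\})\ge\frac{\lambda d\rho}\pi\qquad(0<\rho<\rho_0).
\end{equation}

\medskip
\emph{Step 5: Jensen's formula.} For $0<R<\rho_0$, Jensen's formula together with \eqref{eq:u0} and \eqref{eq:mass} gives
\[
\frac1{2\pi}\int_0^{2\pi}u(Re^{i\theta})\,d\theta=u(0)+\int_0^R\nu(\{\abs w\le\rho\})\frac{d\rho}\rho\ge1+\frac{\lambda dR}\pi.
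\]
On the other hand, $xR<\delta$. So for almost every such $R$, the relations \eqref{eq:u1} and \eqref{eq:u2} bound $u$ by $1-x\Re w$ almost everywhere on the right half of the circle $\abs w=R$, and by $1+(d-x)\abs{\Re w}$ on the left half. Hence
\[
\frac1{2\pi}\int_0^{2\pi}u(Re^{i\theta})\,d\theta\le1+\frac{(d-2x)R}\pi.
\]
It follows that $\lambda d\le d-2x$, contrary to the assumption $x>\frac d2(1-\lambda)$. This completes the proof of Lemma~\ref{lem:key}.
\end{proof}

\section{INTERVALS OF FIXED LENGTH}\label{sec:fixed}

If one is content to lose a factor $T^\varepsilon$, then very short intervals play no part, and both endpoints in Theorem~\ref{thm:main} can be included.

\begin{thm}\label{thm:fixed}
Let $L\in\mathcal S$ have degree $d$, let $m\ge1$ be an integer, and let $\lambda\in[0,1]$ satisfy $\lambda\ge1-2/(dm)$. Suppose that, for every $\varepsilon>0$, the inequality \eqref{eq:Z} holds for all $I=[t,t+h]$ with $\varepsilon\le h\le1$ and $t$ sufficiently large. Then, for every $\varepsilon>0$,
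\[
\int_T^{2T}\abs{L(\tfrac12+it)}^{2m}dt\ll_\varepsilon T^{1+\varepsilon}.
\]
\end{thm}

\begin{rmk}
For $\zeta(s)$, the case $m=2$, $\lambda=0$ is the classical fourth moment bound. The hypothesis with $\lambda=1$ follows from the Lindel\"of hypothesis \cite[Theorems 13.5 and 13.6(A)]{Tit}, and by the theorem it implies the Lindel\"of hypothesis in turn. Thus Theorem~\ref{thm:fixed} interpolates between the fourth moment and Backlund's criterion.
\end{rmk}

\begin{cor}\label{cor:sixth}
Suppose that, for each fixed $0<h\le1$, the interval $[t,t+h]$ contains the ordinates of at least $(\frac13+o(1))\frac h{2\pi}\log t$ zeros of $\zeta(s)$ on the critical line, as $t\to\infty$. Then
\[
\int_T^{2T}\abs{\zeta(\tfrac12+it)}^6dt\ll_\varepsilon T^{1+\varepsilon}.
\]
With $\frac12$ or $\frac23$ in place of $\frac13$, the same bound holds for the eighth or the twelfth moment, respectively.
\end{cor}

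\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $0<\varepsilon<1$, and take $x=\frac1m+\varepsilon$ and $\delta=\varepsilon$. Then $\frac d2(1-\lambda)<x\le2$. Let $j_0$ be the least integer with $r_{j_0}\ge\varepsilon\LL$.

In the proof of Lemma~\ref{lem:key}, the inequality \eqref{eq:Z} was applied only to intervals of length $2\rho V/\LL$ with $\rho$ fixed. If $j\ge j_0$, this length is at least $2\rho\varepsilon$. So, under the present hypothesis, the conclusion of Lemma~\ref{lem:key} holds for all $j\ge j_0$ once $T$ is large.

Since $\log X_{j_0}\le\sqrt{j_0}/\varepsilon$, we have $X_{j_0}=\LL^{o(1)}$. Trivial estimates then show that $\G_{j_0}=[T/2,3T]$, and that $P_j(s_0)=o(\LL)$ for $j\ge j_0$.

Let $t\in\PP$. If $V_{j_0}(t)\le r_{j_0}$, then $W(t)\le T^{3\varepsilon}$. Otherwise \eqref{eq:stop} holds for some $j\ge j_0$. Since $V_j(t)\ll\LL$, there are $O_\varepsilon(1)$ possible values of $j$, and
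\[
W(t)\le R_j(t)e^{\varepsilon V_j(t)+o(\LL)}\le R_j(t)\,T^{O(\varepsilon)},
\]
where the constant in $O(\varepsilon)$ depends only on $f$. For each of these $j$, Lemma~\ref{lem:max} with $B=1$, together with \eqref{eq:rough}, gives
\[
\int_0^{3T}R_j(t)^{2m}dt\ll T^{1+m\varepsilon}\LL^{O(1)}.
\]
The theorem now follows from \eqref{eq:topeaks} with $k=m$, since $\varepsilon$ is arbitrary.
\end{proof}

\section{PROOFS OF COROLLARIES}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:zeta}]
Here $d=N_f=1$. Apply Theorem~\ref{thm:main} with $m=3$, $4$ and $6$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dedekind}]
The function $\zeta_K(s)$ belongs to $\mathcal S$ and has degree $d$ \cite[\S5.10]{IK}. Its coefficient at an unramified prime $p$ is $\chi(\operatorname{Frob}_p)$, where $\chi$ is the permutation character of $G$ on $G/H$. By the Chebotarev density theorem, \eqref{eq:mertens} holds with $N_f=\langle\chi,\chi\rangle=\#H\backslash G/H$. So Theorem~\ref{thm:main} applies.
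\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pi}]
Under the Ramanujan conjecture, $L(s,\pi)$ belongs to $\mathcal S$ \cite[\S5.12]{IK}. By Rankin--Selberg theory it satisfies \eqref{eq:mertens} with $N_f=1$ (see \cite{LWY}). So Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sixth}]
The number of zeros on the critical line with ordinate in $[t,t+h]$ increases with $h$. Hence the assumed lower bound holds uniformly for $\varepsilon\le h\le1$. This number is at most $N^\circ([t,t+h])$, so Theorem~\ref{thm:fixed} applies with $d=1$ and $m=3$, $4$ or $6$.
\end{proof}

\end{document}
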